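\documentclass[a4paper,reqno,12pt]{amsart}

\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dv}{div}

\title[On infinite multiplicity of solitary waves]{On infinite multiplicity of solitary waves with a given Bernoulli constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study solitary gravity waves on a unidirectional flow of finite depth with prescribed vorticity and mass flux. Contrary to a conjecture of Ovsyannikov, two such waves may have the same Bernoulli constant. This was shown by Plotnikov for irrotational flow, and by Kozlov for rotational flow provided that the branch of solitary waves approaches an extreme wave with the angle $120^\circ$. We prove that a single Bernoulli constant is shared by infinitely many solitary waves. We assume only that the speed at the crest is not separated from zero along the branch, and we verify this for all nonnegative and all small vorticities, including the irrotational case. The assumption cannot be dropped: for large negative constant vorticity Ovsyannikov's conjecture is true. The proof rests on an oscillation theory for differences of solitary waves. It also shows that, for every vorticity, a solitary wave is uniquely determined by the speed at its crest.
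\end{abstract}

\maketitle

\section{Introduction}

This paper deals with two-dimensional solitary gravity waves over a horizontal bottom. The flow is unidirectional and may be rotational, and there is no surface tension. When the vorticity and the mass flux are fixed, the Bernoulli constant $R$ determines the laminar flow at infinity, and with it the depth, the Froude number and the flow force. Ovsyannikov's conjecture of 1983 (see \cite{Koz}) says that it also determines the wave. Plotnikov \cite{P} found two different irrotational waves with the same $R$. Kozlov \cite{Koz} treated rotational flows under the assumption that the global branch of solitary waves approaches an extreme wave with the angle $120^\circ$. He obtained infinitely many \emph{pairs} of waves near the first bifurcation point, the Bernoulli constant being allowed to depend on the pair. His argument does not decide whether this point is a turning point or a point of secondary bifurcation.

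Much more is expected. The formal theory of Longuet-Higgins and Fox \cite{LHF} predicts that the speed of irrotational solitary waves oscillates infinitely often about the speed of the highest wave. Here we prove this oscillation, with and without vorticity. It gives infinitely many solitary waves with one and the same Bernoulli constant.

\subsection{Statement of the main results}

In units in which the mass flux and the gravitational constant equal $1$, the stream function $\Psi$ and the profile $\xi$ satisfy
\begin{equation}\label{main}
\begin{aligned}
&\Delta\Psi+\omega(\Psi)=0 &&\text{in } D=\{(X,Y):0<Y<\xi(X)\},\\
&\tfrac12|\nabla\Psi|^2+\xi=R,\quad \Psi=1 &&\text{on } S=\{Y=\xi(X)\},\\
&\Psi=0&&\text{for } Y=0.
\end{aligned}
\end{equation}
The vorticity $\omega\in C^{1,\alpha}([0,1])$, $\alpha\in(0,1)$, is fixed. All H\"older norms are uniform in the horizontal variable. By a \emph{solitary wave} we mean a solution of class $C^{2,\alpha}$ which is even in $X$, has non-constant $\xi$, satisfies $\inf_D\Psi_Y>0$, and tends uniformly to a uniform stream $(U(Y),d)$ as $|X|\to\infty$. Its \emph{crest speed} is
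\[
s=\Psi_Y(0,\xi(0))=\sqrt{2(R-\xi(0))}.
\]
We denote by $R_c$, $d_c$ and $s_c$ the Bernoulli constant, the depth and the surface speed of the critical stream, that is, the stream with Froude number $F=1$ (see Sect.~\ref{Sstream}). Two known facts will be used.

\smallskip
(A) Every solitary wave has $F>1$. Moreover $\xi>d$, and $\Psi_X>0$ for $X>0$, $0<Y\le\xi(X)$. See \cite[Corollary 2.2]{KLW}.

(B) There is a continuous curve of solitary waves which tends to the critical stream in $C^{2,\alpha}$; see \cite{W} and \cite[Theorem 1.2]{Koz}. For each $R$ close to $R_c$ there is at most one solitary wave with $|\xi'|\le1$; see \cite[Theorem 1]{KKL}.
\smallskip

The connected component of the set of solitary waves which contains the curve in (B) will be called the \emph{principal branch}. Our assumption is the following:
\begin{equation}\label{H}
\text{the infimum of the crest speed over the principal branch is zero.}
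\end{equation}
It follows from the assumption made in \cite{Koz}, but it involves neither a limiting wave nor its angle. The Bernoulli constants of solitary waves are bounded (Lemma~\ref{Lcone}). Hence under \eqref{H} there is a sequence of waves on the principal branch along which $s\to0$ and $R$ has a finite limit.

\begin{theorem}\label{T1}
Let \eqref{H} hold and let $R_*$ be any such limit.

{\rm(i)} The principal branch contains infinitely many solitary waves with the Bernoulli constant $R_*$. Their crest speeds form a sequence $s_1>s_2>\cdots$ tending to zero, and $s_j\ge e^{-Cj}$ with $C=C(\omega)$.

{\rm(ii)} The function $R-R_*$ changes sign infinitely many times along the branch. In particular, the branch has infinitely many turning points, and for every $n$ there is a neighborhood of $R_*$ each point of which is the Bernoulli constant of at least $n$ solitary waves.
\end{theorem}

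The next theorem makes this result unconditional for a large class of vorticities. It also shows that no non-uniqueness theorem can hold for all of them.

\begin{theorem}\label{T2}
{\rm(i)} For every $\omega_0>0$ there is $\delta>0$ such that \eqref{H} holds whenever $-\delta\le\omega\le\omega_0$. In particular, Theorem~\ref{T1} applies to irrotational flow, to every $\omega\ge0$, and to every $\omega$ with small $\max|\omega|$.

{\rm(ii)} If $\omega\equiv-b$ and $b$ is sufficiently large, then for each $R$ there is at most one solitary wave.
\end{theorem}

We stress that (ii), like the rest of the paper, concerns unidirectional waves. We do not characterize all vorticities satisfying \eqref{H}. Nor do we prove that the limit $R_*$ is unique; Theorem~\ref{T1} holds for each of its possible values.

\subsection{Main steps of the proof. Parametrization by the crest speed}

We first find a quantity which does determine the wave. Below $\ind$ is the Morse index, i.e. the number of negative eigenvalues of the Fr\'echet derivative on even functions (see Sect.~\ref{Shod}).

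\begin{theorem}\label{T3}
Let $\omega\in C^{1,\alpha}([0,1])$ be arbitrary.

{\rm(i)} Two solitary waves with the same crest speed coincide.

{\rm(ii)} The set $\Sigma$ of all crest speeds is an open subset of $(0,s_c)$. The wave, written in hodograph variables, and its Bernoulli constant $R(s)$ depend analytically on $s\in\Sigma$. The principal branch corresponds to a component $(s_*,s_c)$ of $\Sigma$.

{\rm(iii)} The kernel of the Fr\'echet derivative on even decaying functions is one-dimensional if $R'(s)=0$. Otherwise it is trivial and $(-1)^{\ind(s)}R'(s)>0$.
\end{theorem}

Thus there are no secondary bifurcations of solitary waves. In particular, the first bifurcation point studied in \cite{Koz}, where the index passes from $1$ to $2$, is always a turning point. The assumption \eqref{H} means that $s_*=0$.

Theorem~\ref{T1} is derived from two inequalities on the principal branch:
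\[
1+\#\{\text{sign changes of $R-R(s)$ in }(s,s_c)\}\ \ge\ \ind(s)\ \ge\ C^{-1}\log(1/s)-C.
\]
The right one is proved in Sect.~\ref{Sprop} with explicit test functions. For the left one we place two waves so that their levels $Y=R$ coincide, and we show that the nodal domains of their difference are nested around the crest. It follows that the crests are different, and that the number of intersections of the profiles can change only when the Bernoulli constants become equal. For two infinitely close waves this number is the Morse index. These arguments occupy Sects.~\ref{Snodal} and~\ref{Sbranch}.

Several ingredients have predecessors. Growth of the Morse index near an extreme wave was discovered in \cite{P}, applied to periodic waves in \cite{BDT}, and studied for rotational waves with a $120^\circ$ corner in \cite{KL1}. Quantitative bounds for irrotational periodic waves are given in \cite{Sh}. Nodal domains and the sign of $\Psi_X$ were used in \cite{Koz1} to prove that the eigenvalue at the first bifurcation is simple. Our Lemma~\ref{Llin} is an analogue of an argument of Fall and Weth \cite{FW} for fractional equations, and its nonlinear version uses the sliding method \cite{BN}. Counting intersections in order to detect oscillation of a branch is familiar for radial solutions of supercritical equations; see \cite{Mi}. The pressure inequalities of Sect.~\ref{Sprop} are essentially those of Varvaruca \cite{V1,V2}; see also \cite{W}. Highest periodic waves with $\omega\ge0$ were constructed in \cite{KL2}.

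\subsection{Uniform stream solutions}\label{Sstream}

Let $\Omega(p)=\int_0^p\omega\,d\tau$ and $\theta_0=\sqrt{2\max\Omega}$. The stream $U$ with bottom speed $\theta>\theta_0$ is the inverse function of
\[
H(p;\theta)=\int_0^p\frac{d\tau}{\sqrt{\theta^2-2\Omega(\tau)}}.
\]
Its depth, Bernoulli constant and Froude number are given by
\[
d(\theta)=H(1;\theta),\qquad \mathcal R(\theta)=\tfrac12\theta^2+d(\theta)-\Omega(1),\qquad F^{-2}=\int_0^1H_p^3\,dp .
\]
The depth decreases with $\theta$, while $F$ increases from $0$ to $\infty$. We define $\theta_c$ by $F(\theta_c)=1$. By H\"older's inequality $d\le1$ for $\theta\ge\theta_c$. The pressure and the flow force of a solution of \eqref{main} are
\[
P=R-Y-\tfrac12|\nabla\Psi|^2+\Omega(1)-\Omega(\Psi),\qquad \mathcal S=\int_0^{\xi(X)}(P+\Psi_Y^2)\,dY,
\]
and $\mathcal S$ does not depend on $X$. For streams one has (see \cite[Sect.~1.3]{Koz})
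\begin{equation}\label{RS}
\mathcal R'(\theta)=\theta(1-F^{-2}),\qquad \mathcal S'(\theta)=d(\theta)\mathcal R'(\theta).
\end{equation}
We put $K(p;\theta)=H(p;\theta)-\mathcal R(\theta)$. For every $p\in[0,1]$ this is a strictly decreasing function of $\theta\ge\theta_c$.

\subsection{Partial hodograph transform}\label{Shod}

Take $q=X$ and $p=\Psi$ as independent variables in the strip $Q=\R\times(0,1)$ and write $Y=h(q,p)$. Then $\Psi_Y=1/h_p$ and $\Psi_X=-h_q/h_p$. Our unknown is
\[
k=h-R.
\]
With $L(a,b)=(1+a^2)/(2b)$ the problem \eqref{main} becomes
\begin{equation}\label{hod}
\dv DL(\nabla k)=\omega(p)\ \text{ in }Q,\qquad L_b(\nabla k)=k\ \text{ for }p=1,
\end{equation}
together with $k=-R$ for $p=0$. Note that $R$ does not enter \eqref{hod} and that $k(0,1)=-s^2/2$. We call the lines $p=1$, $p=0$ and $q=0$ the top, the bottom and the axis, and we put $Q_+=Q\cap\{q>0\}$.

By elliptic regularity a solitary wave belongs to $C^{3,\alpha}$. So it converges to its stream $K(\cdot;\theta)$, $\theta>\theta_c$, in local $C^{2,\alpha}$ norms. By (A), $k_q<0$ for $q>0$ and $0<p\le1$.

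The difference of two solutions $k_1,k_2$ of \eqref{hod} satisfies
\begin{equation}\label{lin}
\dv(A\nabla w)=0\ \text{ in }Q,\qquad (A\nabla w)_2=\lambda w\ \text{ for }p=1,
\end{equation}
with $\lambda=1$ and the positive definite matrix $A=\int_0^1D^2L(t\nabla k_1+(1-t)\nabla k_2)\,dt$. The choice $k_1=k_2=k$ gives the linearized problem, which is satisfied by $k_q$.

Suppose that $k_j$ tends to $K(\cdot;\theta_j)$ with $\theta_j>\theta_c$. Then $A$ tends to a diagonal matrix for which $1/A_{22}\le H_p(p;\min\theta_j)^3$. Since $F>1$, there are $\kappa\in(0,1)$ and $M>0$ such that
\begin{equation}\label{adm}
\kappa I\le A\le\kappa^{-1}I,\qquad \int_0^1(A^{-1})_{22}\,dp\le1-\kappa\ \text{ for }|q|\ge M.
\end{equation}
The quadratic form of \eqref{lin} is
\[
a_\lambda(v)=\int_QA\nabla v\cdot\nabla v\,dq\,dp-\lambda\int_\R v(q,1)^2\,dq .
\]
Let $\mathcal H$ be the space of even functions in $H^1(Q)$ vanishing on the bottom. The Morse index of a solitary wave $k$ is the maximal dimension of a subspace of $\mathcal H$ on which the form $a_1$, with $A=D^2L(\nabla k)$, is negative definite.

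\section{Some estimates for solitary waves}\label{Sprop}

\subsection{Bounds for the velocity and the profile}

\begin{lemma}\label{Lsc}
Every solitary wave satisfies $s<s_c$ and $\xi(0)>d_c$.
\end{lemma}

\begin{proof}
Let $K(\cdot;\theta)$ be the limiting stream and assume that $s\ge s_c$. Since $\xi(0)>d$, there is $\theta'\in[\theta_c,\theta)$ with $K(1;\theta')=-s^2/2$. The function $w=k-K(\cdot;\theta')$ is nonpositive on the top, and negative on the bottom and at infinity. Hence $w<0$ in $Q$. As $w(0,1)=0$, Hopf's lemma contradicts the boundary condition in \eqref{lin}. Thus $s<s_c$, and $\xi(0)=R-s^2/2>R_c-s_c^2/2=d_c$.
\end{proof}

\begin{lemma}\label{Lpress}
Consider a solitary wave whose limiting stream has bottom speed $\theta$. Then
\begin{equation}\label{speed}
s^2+2\Omega(1)\le|\nabla\Psi|^2+2\Omega(\Psi)\le\theta^2\quad\text{in }D.
\end{equation}
Assume that either $m\ge0$ and $\omega\ge-2m$, or $m=0$ and $1+\omega(\Psi)\Psi_Y>0$ in $D$. Then
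\begin{equation}\label{press}
P+m(1-\Psi)\ge0\ \text{ in }D,\qquad \Psi_Y\ge s-m(\xi(0)-\xi)\ \text{ on }S.
\end{equation}
\end{lemma}

\begin{proof}
Let $e=(0,1)$ and let $B$ be the cofactor matrix of $D^2\Psi$. We have $\nabla P+e=B\nabla\Psi$, $\Delta P=2\det B$ and $\operatorname{tr}B=-\omega$. The Cayley--Hamilton theorem gives
\[
\tfrac12|\nabla\Psi|^2\Delta P=-|\nabla P+e|^2-\omega(\Psi)\,(\nabla P+e)\cdot\nabla\Psi .
\]
Also $P_Y=-1$ on the bottom. So $P+Y$ solves a homogeneous elliptic equation without a zero order term and satisfies the Neumann condition on the bottom. It equals $\xi$ on $S$ and tends to $d$ at infinity. Therefore $d\le P+Y\le\xi(0)$, which is \eqref{speed}.

The function $\Pi=P+m(1-\Psi)$ vanishes on $S$, is nonnegative at infinity, and has $\Pi_Y<0$ on the bottom. At an interior critical point $\nabla P=m\nabla\Psi$, and so
\[
\tfrac12|\nabla\Psi|^2\Delta\Pi=-1-(2m+\omega)\big(\Psi_Y+\tfrac m2|\nabla\Psi|^2\big)<0 .
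\]
Thus $\Pi$ has no negative minimum, and $\Pi\ge0$. Consequently $\Pi_X\le0$ on $S\cap\{X>0\}$. On $S$ we have $\Psi_X=-\xi'\Psi_Y$, whence
\[
\Pi_X=-\Psi_Y\,\frac{d}{dX}\big(\Psi_Y(X,\xi(X))-m\xi(X)\big).
\]
This proves the second inequality in \eqref{press}.
\end{proof}

A bound for $R$ is contained in \cite{Koz1}. We include a proof because we need it to be uniform in $\omega$.

\begin{lemma}\label{Lcone}
Let $|\omega|\le\omega_0$. There is $C_0=C_0(\omega_0)\ge1$ such that every solitary wave satisfies
\[
R\le C_0,\qquad |\nabla\Psi|\le C_0,\qquad \xi(0)-\xi(X)\le C_0|X|.
\]
\end{lemma}

\begin{proof}
In this proof $C$ depends only on $\omega_0$. From $F(\theta_c)=1$ we get $\theta_c^2\le1+2\omega_0$ and $s_c^2\le1+4\omega_0$. So $R-C\le\xi(0)<R$ by Lemma~\ref{Lsc}. By \eqref{speed}, $|\nabla\Psi|^2\le2R+2\omega_0$. Evaluating the flow force at $X=0$ and at infinity, we find
\[
\xi(0)\Big(\frac R2-\omega_0\Big)\le\mathcal S=\frac{d^2}2+\int_0^dU'^2\,dY\le\frac12+\sqrt{2R+2\omega_0}.
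\]
This gives the first two bounds. They imply $1-\Psi\le C(R-Y)$, and then \eqref{press} with $m=\omega_0/2$ yields $|\nabla\Psi|^2\le C(R-Y)$.

Fix $X>0$ and put $y=\xi(X)$. Integrating $\Delta\Psi=-\omega(\Psi)$ over $D\cap\{Y>y\}$, we obtain
\[
\int_{S\cap\{Y>y\}}|\nabla\Psi|\,d\ell\le\int_{-X}^X\Psi_Y(X',y)\,dX'+2\omega_0X(R-y)\le CX\sqrt{R-y},
\]
where $\ell$ is the arc length. The left-hand side is at least
\[
2\int_y^{\xi(0)}\sqrt{2(R-Y)}\,dY\ge(\xi(0)-y)\sqrt{2(R-y)},
\]
by concavity of the integrand. The third bound follows.
\end{proof}

\subsection{A lower bound for the Morse index}

\begin{proposition}\label{Pind}
There is $C=C(\omega)$ such that the Morse index of every solitary wave is at least $C^{-1}\log(1/s)-C$.
\end{proposition}

\begin{proof}
In the variables $(X,Y)$ the form is $a_1(v)=\int_D\Psi_Y^2|\nabla v|^2\,dX\,dY-\int_Sv^2\,dX$. On $S$ put $V=|\nabla\Psi|$ and $\beta=\arctan\xi'$. Let $n$ be the outward normal and $\tau=(\cos\beta,\sin\beta)$. Differentiation of $\nabla\Psi=Vn$ and $V^2=2(R-\xi)$ along $S$ gives $\Psi_{n\tau}=-V^{-1}\sin\beta$ and $\Psi_{\tau\tau}=-V\beta_\ell$. Hence $\Psi_{nn}=V\beta_\ell-\omega(1)$ and
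\[
\frac{\partial_n\Psi_Y}{\Psi_Y}=\beta_\ell-\frac{\omega(1)}V-\frac{\sin^2\beta}{V^2\cos\beta}.
\]
Let $v=f/\Psi_Y$, where $f$ is an even Lipschitz function with compact support which vanishes on the bottom. Integrating by parts and using $\Delta\Psi_Y=-\omega'(\Psi)\Psi_Y$, we get
\begin{equation}\label{form}
a_1(v)=\int_D\big(|\nabla f|^2-\omega'(\Psi)f^2\big)\,dX\,dY-\int_S\Big(\frac{\cos\beta}{V^2}+\beta_\ell-\frac{\omega(1)}V\Big)f^2\,d\ell .
\end{equation}

Let $\Lambda>2$, $r\ge s^2$ and $2\Lambda r\le d_c$. We take for $f$ the piecewise linear function of the distance $\varrho$ to the crest which equals $1$ on $[2r,\Lambda r]$ and $0$ outside $[r,2\Lambda r]$. It vanishes on the bottom by Lemma~\ref{Lsc}. In the following estimates the constants do not depend on $\Lambda$, $r$ or the wave.

The integral over $D$ in \eqref{form} is bounded. Since $|\beta|<\pi/2$ and $\varrho$ is monotone on each half of $S$, integration by parts gives $|\int_S\beta_\ell f^2d\ell|\le2\pi$. Next, $d\ell\le dX+|d\xi|=dX+V|dV|$, and so
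\[
\frac{|\omega(1)|}V\,d\ell\le\frac{dX}{2V^2}+\frac{\omega(1)^2}2\,dX+|\omega(1)|\,|dV| .
\]
The total variation of $V$ is at most $2C_0$. Therefore
\[
a_1(v)\le C-\frac12\int_S\frac{f^2}{V^2}\,dX .
\]
By Lemma~\ref{Lcone}, on $S$ we have $V^2\le s^2+2C_0|X|$ and $|X|\le\varrho\le2C_0|X|$. Hence $f=1$ and $V^2\le3C_0|X|$ for $2r\le|X|\le\Lambda r/(2C_0)$. Thus
\[
a_1(v)\le C-\frac1{3C_0}\log\frac{\Lambda}{4C_0}<0
\]
for a sufficiently large $\Lambda=\Lambda(\omega)$. The functions corresponding to $r=s^2(2\Lambda)^j$, $j=0,1,\dots$, are supported in non-overlapping annuli. At least $\log(d_c/s^2)/\log(2\Lambda)-1$ of them satisfy $2\Lambda r\le d_c$.
\end{proof}

\section{Nodal analysis of a linear problem}\label{Snodal}

In this section $\lambda\in[0,1]$, and $A$ is any symmetric matrix of class $C^{1,\alpha}(\overline Q)$ satisfying \eqref{adm}.

\subsection{Size of nodal domains}

\begin{lemma}\label{Lpiece}
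Let $u\not\equiv0$ be a bounded Lipschitz function on $\overline Q$ which vanishes on the bottom and is a classical solution of \eqref{lin} on the set $\{u\ne0\}$. Then $e^{\epsilon|q|}u\in H^1(Q)$ for some $\epsilon>0$, and $a_\lambda(u)=0$. Moreover, the set
\[
E=\{q\in[-M,M]:u(q,1)\ne0\}
\]
has measure at least $2l_0$, where $l_0>0$ depends only on $\kappa$.
\end{lemma}

\begin{proof}
Since $u_p^2\le(A^{-1})_{22}\,A\nabla u\cdot\nabla u$, it follows from \eqref{adm} that
\begin{equation}\label{trace}
u(q,1)^2\le(1-\kappa)\int_0^1A\nabla u\cdot\nabla u\,dp\quad\text{for almost all }|q|\ge M.
\end{equation}
The same is true for any $H^1$ function vanishing on the bottom. Let $\chi(q)$ be a Lipschitz function which decays exponentially together with $\chi'$. Testing \eqref{lin} with $\chi^2(|u|-\delta)_+\operatorname{sign}u$ and letting $\delta\to0$, we obtain
\begin{equation}\label{IMS}
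a_\lambda(\chi u)=\int_QA_{11}\chi'^2u^2\,dq\,dp .
\end{equation}
Take $\chi=\zeta(q)\min(e^{\epsilon|q|},e^{\epsilon(2n-|q|)})$, where the cut-off function $\zeta$ vanishes for $|q|\le M$ and equals $1$ for $|q|\ge M+1$. By \eqref{trace}, \eqref{IMS} and the Poincar\'e inequality,
\[
\kappa a_0(\chi u)\le C+C\epsilon^2a_0(\chi u),
\]
with $C$ independent of $n$. Choosing $\epsilon$ small and letting $n\to\infty$, we get the decay. Now we may let $\chi\to1$ in \eqref{IMS}, which gives $a_\lambda(u)=0$. Finally, by \eqref{trace} and the trace theorem,
\[
\kappa a_0(u)\le\int_Eu(q,1)^2dq\le|E|^{1/2}\|u(\cdot,1)\|_{L^4}^2\le C(\kappa)|E|^{1/2}a_0(u).\qedhere
\]
\end{proof}

If $u$ vanishes for $q\le0$, then this proof uses the matrix $A$ only for $q\ge0$.

\subsection{Nested nodal domains}

A \emph{nodal domain} of $w$ is a connected component of the set $\{w\ne0\}$ in $\overline Q$. An even solution $w\in C^{2,\alpha}(\overline Q)$ of \eqref{lin}, $w\not\equiv0$, will be called \emph{admissible} if it has the following two properties.

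\smallskip
(N1) On the bottom $w$ equals a constant $c(w)$. If $c(w)\ne0$, then $c(w)w>0$ for all large $|q|$.

(N2) Every nodal domain of $w$ meets the axis.

\begin{proposition}\label{Pnest}
Let $w$ be admissible. Then $w(0,1)\ne0$. The function $w(\cdot,1)$ has a finite number $N(w)$ of zeros in $(0,\infty)$ and changes sign at each of them. If $w(0,1)>0$, then
\begin{equation}\label{sign}
(-1)^{N(w)}c(w)>0\ \text{ when }c(w)\ne0,\qquad (-1)^{N(w)}w_p(\cdot,0)\ge0\ \text{ when }c(w)=0.
\end{equation}
\end{proposition}

\begin{proof}
By (N2) every nodal domain $G$ is symmetric. Put $I_G=\{q\ge0:(q,1)\in G\}$. At most one nodal domain meets the bottom, and for this domain $I_G$ is unbounded by (N1). For every other $G$, Lemma~\ref{Lpiece} applied to $w1_G$ gives
\begin{equation}\label{gap}
|I_G\cap[0,M]|\ge l_0 .
\end{equation}
So there are finitely many nodal domains, and each of them meets the top.

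By uniqueness for the Cauchy problem, $w$ does not vanish on an interval of the top. By Hopf's lemma and the boundary condition, $w$ takes both signs in every neighborhood of a zero lying on the top. Hence each such zero belongs to the closure of a positive and of a negative nodal domain.

We order the points of the curve $\Gamma=\partial Q_+$ by running through the bottom, the axis and the top. Let $G\ne G'$ be nodal domains. The folding $q\mapsto|q|$ shows that $G\cap\overline{Q_+}$ is path connected and $\overline{G'}\cap\overline{Q_+}$ is connected. These sets are disjoint. The Jordan curve theorem therefore gives the following rule.

\smallskip
$(*)$ If $Z_1,Z_2\in G\cap\Gamma$, then either all points of $\overline{G'}\cap\Gamma$ lie between $Z_1$ and $Z_2$, or none of them does.
\smallskip

Suppose that $w(\cdot,1)$ has a zero between two points of $I_G$. This zero belongs to some $\overline{G'}$ with $G'\ne G$, and $G'$ also meets the axis. This contradicts $(*)$. Thus each $I_G$ is an interval, and $w(\cdot,1)$ has finitely many zeros.

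Let $q_0\ge0$ be one of these zeros and let $(q_0,1)\in\overline{G'}$. Then $q_0$ is an end point of $I_{G'}$. Indeed, otherwise some other interval $I_G$ lies between $q_0$ and $I_{G'}$, and $(*)$ fails for $Z_1$ on the axis and $Z_2\in I_G\times\{1\}$. So $q_0$ is an end point of two intervals on which $w$ has opposite signs. It follows that $q_0>0$ and that $w(\cdot,1)$ changes sign at $q_0$.

Let $w(0,1)>0$ and let $G$ be the domain with unbounded $I_G$. The sign of $w$ in $G$ is $(-1)^{N(w)}$. By (N1) this proves \eqref{sign} for $c(w)\ne0$. Let $c(w)=0$, and take $Z_1\in G$ on the axis and $Z_2\in I_G\times\{1\}$. Every other domain $G'$ has points between $Z_1$ and $Z_2$, so by $(*)$ its closure does not meet the bottom. Hence $(-1)^{N(w)}w\ge0$ near the bottom, which completes the proof.
\end{proof}

\begin{lemma}\label{Ljump}
Let $w_t$ be a family of admissible solutions with $w_t(0,1)=1$ which is continuous in the uniform norm. The data $A$ and $\lambda$ may depend on $t$, but let $\kappa$ and $M$ be locally independent of $t$. Then
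\[
N(w_{t_0})\le N(w_t)\le N(w_{t_0})+1\quad\text{for $t$ close to $t_0$}.
\]
The number $N(w_t)$ is locally constant where $c(w_t)\ne0$. Its values on the two sides of an isolated zero of $c(w_t)$ differ by one if $c(w_t)$ changes sign, and are equal otherwise.
\end{lemma}

\begin{proof}
The left inequality holds because sign changes persist. By \eqref{gap}, all positive zeros of $w_t(\cdot,1)$, except possibly the last one, lie in $[0,M]$ at mutual distances at least $l_0$. As $t\to t_0$ they approach distinct zeros of $w_{t_0}(\cdot,1)$. This gives the right inequality. The remaining assertions follow because, by \eqref{sign}, the sign of $c(w_t)$ determines the parity of $N(w_t)$.
\end{proof}

\section{The branch of solitary waves}\label{Sbranch}

\subsection{Lemmas}

We show that the theory of Sect.~\ref{Snodal} applies both to differences of solitary waves and to the linearized problem.

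\begin{lemma}\label{Ldiff}
The difference $w=k_1-k_2$ of two distinct solitary waves is admissible.
\end{lemma}

\begin{proof}
Let $K(\cdot;\theta_j)$ be the limit of $k_j$. Property (N1) holds because $K$ is strictly decreasing in $\theta$. Suppose that a nodal domain $G$ does not meet the axis. Then it does not meet the bottom, where $w$ is constant. We may assume that $G\subset\{q>0\}$ and $k_1>k_2$ in $G$.

On $\overline{Q_+}$ define the following solutions of \eqref{hod}:
\[
k^\tau(q,p)=\begin{cases}k_1\big(q+\tan\frac{\pi\tau}2,\,p\big),&0\le\tau<1,\\[2pt] K\big(p;\theta_1+(\tau-1)\theta_2\big),&1\le\tau\le2.\end{cases}
\]
This family is continuous in $C^1(\overline{Q_+})$. It satisfies $k^\tau\le k_1$, and for $\tau>0$ the inequality is strict on the top. The function $z^\tau=k^\tau-k_2$ solves \eqref{lin} for $q\ge0$, with a matrix satisfying \eqref{adm} for some $\kappa$ and $M$ independent of $\tau$. Put
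\[
u^\tau=(z^\tau)_+1_G=\min\big((z^\tau)_+,\,w1_G\big),
\]
extended by zero to $q<0$. Either $u^\tau\equiv0$ or Lemma~\ref{Lpiece} applies to it. The set $T=\{\tau\in(0,2]:u^\tau\equiv0\}$ is closed in $(0,2]$. It contains $2$, since $k^2<K(\cdot;\theta_2)\le k_2$.

We show that $T$ is open. Let $\tau\in T$, so that $z^\tau\le0$ in $G$, and let $I=\{q:(q,1)\in G\}$. On $\partial I$ we have $w(\cdot,1)=0$ and hence $z^\tau(\cdot,1)<0$. Suppose that $z^\tau(\cdot,1)$ vanishes somewhere in a component of $I$. At the leftmost such point Hopf's lemma gives $(A\nabla z^\tau)_2>0$, contrary to the boundary condition. Thus $z^\tau(\cdot,1)<0$ on the compact set $\overline I\cap[0,M]$. This inequality persists for $\tau'$ close to $\tau$, and then $u^{\tau'}\equiv0$ by Lemma~\ref{Lpiece}.

Consequently $T=(0,2]$. Letting $\tau\to0$, we obtain $k_1\le k_2$ in $G$, a contradiction.
\end{proof}

\begin{lemma}\label{Llin}
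Let $k$ be a solitary wave, $A=D^2L(\nabla k)$ and $\lambda\in[0,1]$. Every even solution $v\in C^{2,\alpha}(\overline Q)$ of \eqref{lin}, $v\not\equiv0$, which satisfies {\rm(N1)} is admissible.
\end{lemma}

\begin{proof}
The function $\varphi=-k_q$ solves \eqref{lin} with $\lambda=1$ and is positive on $\{q>0,\ 0<p\le1\}$. For smooth $u$ with compact support in this set,
\[
a_1(u)=\int_{Q_+}\varphi^2A\nabla(u/\varphi)\cdot\nabla(u/\varphi)\,dq\,dp\ge0 .
\]
By density $a_1\ge0$ on all functions in $H^1(Q_+)$ which vanish on the axis and on the bottom.

Suppose that $v>0$ in a nodal domain $G\subset\{q>0\}$. By Lemma~\ref{Lpiece}, $u=v1_G$ is such a function, and $a_1(u)\le a_\lambda(u)=0$. So $u$ minimizes $a_1$, and therefore $\dv(A\nabla u)=0$ in $Q_+$. By the strong maximum principle $u>0$ in $Q_+$. Hence $v>0$ in $Q_+$ and $v=0$ on the axis. Hopf's lemma gives $v_q(0,p)>0$ for $0<p<1$, which is impossible for an even function.
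\end{proof}

\subsection{Proof of Theorem \ref{T3}}

Assertion (i) follows from Lemma~\ref{Ldiff} and Proposition~\ref{Pnest}, since $k(0,1)=-s^2/2$.

Let $\mathbf X$ consist of the even functions in $C^{2,\alpha}(\overline Q)$ which vanish on the bottom and whose local norms tend to zero as $|q|\to\infty$. Let $\mathbf Y$ consist of the even pairs in $C^{0,\alpha}(\overline Q)\times C^{1,\alpha}(\R)$ whose local norms tend to zero. Fix a solitary wave $k$, put $A=D^2L(\nabla k)$, and define
\[
\mathcal L_\lambda v=\big(\dv(A\nabla v),\ ((A\nabla v)_2-\lambda v)|_{p=1}\big),\qquad\lambda\in[0,1].
\]
Since $\lambda<F^2$, the limit of this operator at infinity is invertible. By the usual Schauder argument (see \cite{W}), $\mathcal L_\lambda:\mathbf X\to\mathbf Y$ has a closed range and a finite-dimensional kernel. The operator $\mathcal L_0$ is invertible because $a_0$ is coercive. So all $\mathcal L_\lambda$ are Fredholm operators of index zero.

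The positive function
\[
e_\lambda(p)=1+\frac{\lambda}{1-\lambda F^{-2}}\int_0^pH_p^3\,dp'
\]
solves the limit problem, and so $\mathcal L_\lambda e_\lambda\in\mathbf Y$. Consider the operator
\[
\mathcal M_\lambda:\mathbf X\times\R\to\mathbf Y\times\R,\qquad \mathcal M_\lambda(u,c)=\big(\mathcal L_\lambda v,\ v(0,1)\big),\quad v=u+ce_\lambda .
\]
It is a Fredholm operator of index zero. It is injective by Lemma~\ref{Llin} and Proposition~\ref{Pnest}. Hence it is invertible. We denote by $v_\lambda=u_\lambda+c(\lambda)e_\lambda$ the unique solution of \eqref{lin} of this form with $v_\lambda(0,1)=1$. It is admissible and depends continuously on $\lambda$.

To prove (ii), write solitary waves as $k=K(\cdot;\theta(R))+u$, where $u\in\mathbf X$ and $\theta(R)>\theta_c$ is the root of $\mathcal R(\theta)=R$. The equations \eqref{hod} and $k(0,1)=-s^2/2$ form an analytic system for $(u,R)$ with values in $\mathbf Y\times\R$. Since $\partial_RK=-e_1$, its derivative is $(\dot u,\dot R)\mapsto\mathcal M_1(\dot u,-\dot R)$. By the implicit function theorem and (i), the set $\Sigma$ is open, and the wave $k^{(s)}$ with crest speed $s$ is analytic in $s$, as is $R(s)$. Lemma~\ref{Lsc} gives $\Sigma\subset(0,s_c)$. By (B) the principal branch corresponds to a component $(s_*,s_c)$. Moreover, (B) and (i) imply that
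\begin{equation}\label{small}
k^{(s)}\to K(\cdot;\theta_c)\text{ in }C^1(\overline Q)\text{ as }s\to s_c,\qquad R\text{ is strictly decreasing near }s_c.
\end{equation}

Differentiating the system with respect to $s$, we obtain
\begin{equation}\label{v1}
v_1=-s^{-1}\partial_sk^{(s)},\qquad c(1)=s^{-1}R'(s).
\end{equation}
Since $\mathcal M_\lambda$ is injective, the kernel of $\mathcal L_\lambda$ in $\mathbf X$ is spanned by $v_\lambda$ if $c(\lambda)=0$, and is trivial otherwise. So (iii) follows from \eqref{v1}, \eqref{sign} and the next proposition.

\begin{proposition}\label{Psturm}
The Morse index of a solitary wave equals $N(v_1)$.
\end{proposition}

\begin{proof}
Equip $\mathcal H$ with the norm $a_0^{1/2}$. The form $\int_\R v(q,1)^2dq$ defines a bounded self-adjoint operator on $\mathcal H$. By \eqref{trace} it is the sum of a compact operator and an operator of norm at most $1-\kappa$. Hence the Morse index is the number of its eigenvalues $1/\lambda>1$, counted with multiplicity. By local estimates the eigenfunctions lie in $\mathbf X$. Conversely, the kernel of $\mathcal L_\lambda$ lies in $\mathcal H$ by Lemma~\ref{Lpiece}. So the index equals the number of zeros of $c(\lambda)$ in $(0,1)$.

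We have $v_0\equiv1$, so that $c(0)=1$ and $N(v_0)=0$. Let $c(\mu)=0$ for some $\mu\in(0,1]$. Then $v_\mu$ and its gradient decay exponentially, and Green's formula gives
\[
c(\lambda)\int_\R(A_{22}\,\partial_pv_\mu)(q,0)\,dq=(\mu-\lambda)\int_\R(v_\lambda v_\mu)(q,1)\,dq .
\]
The last integral is positive for $\lambda$ close to $\mu$. By \eqref{sign}, $(-1)^{N(v_\mu)}c(\lambda)$ therefore has the sign of $\mu-\lambda$. Lemma~\ref{Ljump} and \eqref{sign} now show that, for $\lambda$ close to $\mu$,
\[
N(v_\lambda)=N(v_\mu)\ \text{ if }\lambda<\mu,\qquad N(v_\lambda)=N(v_\mu)+1\ \text{ if }\lambda>\mu .
\]
Elsewhere $N(v_\lambda)$ is locally constant. Thus $N(v_1)$ also equals the number of zeros of $c$ in $(0,1)$.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}

By analyticity and \eqref{small}, for each $t_0\in(s_*,s_c)$ the interval $[t_0,s_c)$ splits into finitely many intervals on which $R$ is strictly monotone.

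\begin{proposition}\label{Pcount}
For every $s\in(s_*,s_c)$ the function $R(t)-R(s)$ changes sign at least $\ind(s)-1$ times in the interval $s<t<s_c$.
\end{proposition}

\begin{proof}
Let $w_s=v_1$ be the function \eqref{v1}, and put
\[
w_t=\frac{2(k^{(s)}-k^{(t)})}{t^2-s^2}\quad\text{for }s<t<s_c .
\]
By Lemmas~\ref{Ldiff} and~\ref{Llin} this family satisfies the assumptions of Lemma~\ref{Ljump}. For $t>s$ the number $c(w_t)$ has the sign of $R(t)-R(s)$. By Proposition~\ref{Psturm}, $N(w_t)\ge\ind(s)$ when $t$ is close to $s$.

The function $k^{(s)}(q,1)-K(1;\theta_c)$ is positive at $q=0$, has a negative derivative for $q>0$, and has a negative limit at infinity. By \eqref{small}, $N(w_t)=1$ when $t$ is close to $s_c$. It remains to apply the last two assertions of Lemma~\ref{Ljump}.
\end{proof}

Now let $s_*=0$ and let $R_*$ be a limit point of $R(s)$ as $s\to0$. We claim that $R-R_*$ takes both signs in every interval $(0,t_0]$. Suppose that $R\ge R_*$ on such an interval. Then, after decreasing $t_0$ if necessary, there is a sequence $t_j\to0$ such that
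\[
R\ge R(t_j)\quad\text{on }[t_j,t_0].
\]
Indeed, if $R=R_*$ at arbitrarily small points, we take these points. Otherwise we may assume that $R>R_*$ on $(0,t_0]$, and we let $t_j$ be a minimum point of $R$ on $[t_0/j,t_0]$. These points tend to zero because the infimum $R_*$ is not attained.

The function $R-R(t_j)$ does not change sign in $(t_j,t_0)$. The number of its zeros in $[t_0,s_c)$ is bounded independently of $j$. By Proposition~\ref{Pcount} the sequence $\ind(t_j)$ is bounded, which contradicts Proposition~\ref{Pind}. The case $R\le R_*$ is treated in the same way, with maxima in place of minima.

This proves the claim. Assertion (ii) follows from it by the intermediate value theorem. The zeros of $R-R_*$ in $(0,s_c)$ can accumulate only at $0$, so they form an infinite sequence $s_1>s_2>\cdots$. Propositions~\ref{Pcount} and~\ref{Pind} give
\[
j\ge\ind(s_j)\ge C^{-1}\log(1/s_j)-C,
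\]
which completes the proof of (i). \qed

\subsection{Proof of Theorem \ref{T2}(i)}

Take $C_0=C_0(\omega_0)$ from Lemma~\ref{Lcone}, put $\delta=\min(\omega_0,1/(7C_0^2))$, and let $-\delta\le\omega\le\omega_0$. We first estimate $\Psi_Y$ from below in terms of the crest speed. Since $1+\omega\Psi_Y\ge1-\delta C_0>0$, we may take $m=0$ in \eqref{press}. So $\Psi_Y\ge s$ on $S$.

If $\Omega(1)\ge0$, then $\Psi_Y\ge s$ on the bottom by \eqref{speed}. If $\Omega(1)<0$, then $|\Omega|\le\delta$ on $[0,1]$. In this case the stream with bottom speed $2\sqrt\delta$ has depth at least $(6\delta)^{-1/2}>C_0>\xi(0)$. The maximum principle gives $h\le H(\cdot;2\sqrt\delta)$ in $Q$, and therefore $\Psi_Y\ge2\sqrt\delta$ on the bottom. Since $\Delta\Psi_Y\le\gamma^2\Psi_Y$ with $\gamma=(\max|\omega'|)^{1/2}$, in both cases the maximum principle yields
\begin{equation}\label{low}
\Psi_Y\ge\min(s,2\sqrt\delta)\,e^{-\gamma Y}\quad\text{in }D.
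\end{equation}

Suppose that $s_*>0$ and let $s\downarrow s_*$. By \eqref{low} and Lemma~\ref{Lcone}, the quantities $R$, $h_q$, $h_p$ and $1/h_p$ remain bounded. Local estimates (\cite[Chapter 10]{LU}; see also \cite[Lemma 2.3]{Koz}) give a uniform $C^3$ bound. A subsequence converges locally to a solution $k$ of \eqref{hod} which is even, is nonincreasing for $q>0$, and has $k(0,1)=-s_*^2/2$. Its Bernoulli constant and flow force are $\mathcal R(\theta)$ and $\mathcal S(\theta)$ for some $\theta\ge\theta_c$.

By monotonicity, $k$ tends at infinity to a stream $K(\cdot;\theta')$ with the same two constants. If $\theta'\ne\theta$, then $\theta'<\theta_c<\theta$, and \eqref{RS} leads to the contradiction
\[
0=\mathcal S(\theta)-\mathcal S(\theta')=\int_{\theta'}^\theta(d(\tau)-d_c)\,\mathcal R'(\tau)\,d\tau<0 .
\]
So $\theta'=\theta$. The surface speed of this stream is at least $s_c>s_*$, and hence $k$ is not the stream itself. Thus $k$ is a solitary wave and $s_*\in\Sigma$. This is impossible, since $s_*$ is an end point of a component of the open set $\Sigma$. \qed

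\subsection{Proof of Theorem \ref{T2}(ii)}

Let $\omega\equiv-b$. We put $(x,y,\eta)=\sqrt{b/2}\,(X,Y,\xi)$ and $\varepsilon=(2/b)^{3/2}$, and from now on we measure $\theta$, $d$, $s$ and $h$ in the new units. Then $\Delta\Psi=2$ and $U(y)=\theta y+y^2$. The Bernoulli condition reads
\[
|\nabla\Psi|^2=\sigma^2-2\varepsilon(\eta-d),\qquad \sigma^2=\theta^2+4 .
\]
Let $a=\eta(0)-d$, so that $s^2=\sigma^2-2\varepsilon a$. Since $F^{-2}=\varepsilon\int_0^d(\theta+2y)^{-2}dy<\varepsilon/(2\theta)$, we have $\theta_c<\varepsilon/2$. Lemma~\ref{Lsc} and Lemma~\ref{Lpress} with $m=b/2$ give
\begin{equation}\label{resc}
\theta^2<2\varepsilon a+\frac{\varepsilon^2}4,\qquad s^2-4(1-\Psi)\le|\nabla\Psi|^2\le\sigma^2,\qquad \Psi_y\ge s-a\ \text{ on }S.
\end{equation}

\smallskip
\emph{Step 1. All solitary waves are small.} The limits in this step are taken as $\varepsilon\to0$, and they are uniform over all solitary waves. The vector field
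\[
\big(\tfrac12(\Psi_x^2-\Psi_y^2)+2(1-\Psi),\ \Psi_x\Psi_y\big)
\]
is divergence free. Consider its outward flux through the boundary of the fluid region where $x>0$ and $y_1<y<d+l$, for $d<y_1<d+l\le d+a$. Put $\mu=1-\Psi(0,d)\le1$. The flux through the free surface is $\frac12\int|\nabla\Psi|^2dy$, and the flux through the axis is at least $-2\mu l$. Since $\Psi_x\ge0$, the flux through the upper side is nonnegative, and the flux through the lower side is at least $-\sigma\mu$. Letting $y_1\to d$, we get
\begin{equation}\label{mom}
(\sigma^2-4\mu)\,l-\varepsilon l^2\le2\sigma\mu\quad\text{for }0\le l\le a .
\end{equation}

If $\theta\ge\varepsilon$, then \eqref{resc} allows us to take $l=\theta^2/(4\varepsilon)$, and \eqref{mom} gives $3\theta^4\le32\varepsilon\sqrt{\theta^2+4}$. Hence $\theta\to0$, $d\to1$ and $\sigma\to2$.

The function $U-\Psi$ is harmonic and nonnegative for $0<y<d$ and vanishes for $y=0$. Its $y$-derivative at the origin is less than $\theta$, because the flow is unidirectional. By Harnack's inequality and Hopf's barrier, $(U-\Psi)(0,y)\le C(y)\theta$ for each fixed $y<1$ and small $\varepsilon$. So $\Psi(0,y)\to y^2$ for all $y<1$, and therefore $\mu\to0$. Now \eqref{mom} with $l=\min(a,1)$ shows that $a\to0$.

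By \eqref{resc}, both $\Psi_y$ and $|\nabla\Psi|$ tend to $2$ on $S$. Thus $\sup|\eta'|\to0$, and $\sup|h_q|\to0$ by the maximum principle. Using \eqref{resc} again, we see that $h_p$ and $1/h_p$ are uniformly bounded for $p\ge1/2$. The local estimates cited above give a uniform $C^3$ bound for $\eta$. By interpolation and the Schauder estimate for the Dirichlet problem,
\begin{equation}\label{close}
\eta\to1\ \text{ in }C^{2,\alpha}(\R),\qquad \phi(x,z):=\Psi(x,z\eta(x))\to z^2\ \text{ in }C^{2,\alpha}(\overline Q).
\end{equation}

\smallskip
\emph{Step 2. Uniqueness.} We regard \eqref{main} as a problem for $(\phi,\eta)$ in the fixed strip. Its linearization at $(z^2,1)$ with $\varepsilon=0$ is reduced by the invertible substitution $W=\dot\phi-2z^2\dot\eta$ to the operator
\[
W\mapsto\big(\Delta W,\ (W_z-W)|_{z=1}\big),\qquad W|_{z=0}=0 .
\]
The exponents $\nu$ of its separated solutions $e^{-\nu x}W(z)$ are the real roots of $\tan\nu=\nu$. None of them lies in $(0,\pi]$. So this operator is an isomorphism between the H\"older spaces with the weight $e^x$; see \cite{MP}.

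Let $Z$ be the difference of two pairs $(\phi,\eta)$ with the same $\varepsilon$ and $\theta$, each of which is a translate of a solitary wave or the stream itself. By \eqref{close}, $Z$ solves a homogeneous linear problem whose operator is a small perturbation of the above one in the weighted spaces. Since $Z$ is bounded, for small $\varepsilon$ we have the implication
\begin{equation}\label{fast}
Z=O(e^{-x})\text{ in local $C^{2,\alpha}$ norms as }x\to+\infty\quad\Longrightarrow\quad Z\equiv0 .
\end{equation}

Fix a small $\varepsilon$ and a value of $\theta$ for which there is a solitary wave. The linearization at the stream $(U,d)$ has simple exponents $\pm\nu_j$ with $0<\nu_1<1<\nu_2<\cdots$. Here $\nu_1>0$ because $F>1$, and $\nu_1<1<\nu_2$ by continuity. Solitary waves converge to the stream exponentially, by Lemma~\ref{Lpiece} applied to $k-K$. Hence $Z$ decays exponentially, and the coefficients of its problem converge exponentially to those of this linearization. The standard asymptotic theorem in a cylinder \cite{MP,KM} says that the $\eta$-component of $Z$ equals $(\gamma+o(1))e^{-\nu_1x}$ as $x\to+\infty$, and that $Z=O(e^{-\nu x})$ for every $\nu<\nu_2$ if $\gamma=0$. By \eqref{fast}, $\gamma=0$ implies $Z\equiv0$.

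Apply this first to a solitary wave and the stream. Since $\eta>d$, we obtain $\eta-d=(\gamma+o(1))e^{-\nu_1x}$ with $\gamma>0$. Given two solitary waves with the same Bernoulli constant, we can therefore translate one of them so that their coefficients $\gamma$ agree. Their difference then vanishes. Since each of the original waves has its only crest at $x=0$, the translation is trivial and the waves coincide. \qed

\end{document}
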